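\documentclass[3p,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{frontmatter}
\title{Finite-time singularities of gradients to non-diagonal parabolic systems\\ with shear-dependent viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a smooth, unforced flow of a four-dimensional generalized Newtonian fluid can lose continuity of its gradient in finite time, although the viscosity is a smooth function of the shear rate and the stress is uniformly monotone. For a parabolic system of Hencky type the gradient becomes unbounded. In both cases the smooth data that lead to a singularity are dense in $W^{1,p}$ for every finite $p$.
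\end{abstract}
\end{frontmatter}

\section{Introduction}

\noindent
By the work of Uhlenbeck \cite{Uhl} and of DiBenedetto and Friedman \cite{DF}, solutions to systems of $p$-Laplace type have H\"older continuous gradients everywhere. The reason is that the nonlinearity is a scalar coefficient depending on $|\nabla u|$ only. In continuum mechanics the coefficient depends instead on the modulus of the symmetric gradient $\D u$, or of its trace-free part $\D^\circ u$. The two standard examples are the generalized Newtonian fluid
\begin{equation}\label{fluid}
u_{,t}+\vartheta\, (u\cdot\nabla) u-\divv\big[\nu(|\D u|)\,\D u\big]+\nabla\pi=0,\qquad \divv u=0,
\end{equation}
with ($\vartheta=1$) or without ($\vartheta=0$) convection, and the parabolic system given by Hencky's law
\begin{equation}\label{hencky}
u_{,t}-\divv\big[\nu(|\D^\circ u|)\,\D^\circ u+K(\divv u)I\big]=0 .
\end{equation}
The basic regularity question for such models is whether a smooth datum generates a solution that stays smooth.

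We recall what is known. Smoothness persists for a short time, see Bothe and Pr\"uss \cite{BP}, and for all times in the plane, see Ne\v cas and \v Sver\'ak \cite{NS} and Kaplick\'y, M\'alek and Star\'a \cite{KMS}. In higher dimensions one has partial regularity. It was proved by Seregin \cite{Ser} for three-dimensional fluids, and by Burczak \cite{Bur}, with the caloric approximation of \cite{DMS}, for a general class of systems that contains \eqref{hencky}. Everywhere regularity in the symmetric-gradient setting is named in \cite{Bur} as the central open problem; see \cite{BK,BD} for later accounts and \cite{ISSV} for recent results on nearly linear stationary systems. On the negative side, singularities arise from smooth data for parabolic systems with coefficients depending on $(x,t)$ or on $u$, see Star\'a and John \cite{SJ} and Mooney \cite{Moo}. Uniformly convex functionals have singular minimizers, see Ne\v cas \cite{Nec}, \v Sver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MS}. These examples use the freedom to choose a whole tensor of coefficients, or an integrand of many variables. In \eqref{fluid} and \eqref{hencky} only one function of one variable is at our disposal.

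In this paper we answer the above question in the negative in dimension four. For a suitable smooth $\nu$, \emph{every} smooth datum can be modified in a small ball, by a smooth field that is small in $W^{1,p}$, so that the solution becomes singular at the center of the ball at a prescribed small time. There is no force and no boundary. In particular, the singular set in the theorem of \cite{Bur} cannot be removed by assuming smooth data, even for the law \eqref{hencky}. The main tool is a general principle, valid in all dimensions: any homogeneous stationary singularity of a uniformly monotone system is attained in finite time from smooth data, however unstable or degenerate it may be.

Let us be clear about the limits of the result. The viscosity is constructed together with the singularity. It is not a power law, so we do not decide the case of the symmetric $p$-Laplacian itself. We do not decide the three-dimensional case either.

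\section{Notation and statement of the result}

We write $\D u=(\nabla u+\nabla^Tu)/2$ and $E^\circ=E-\frac1d(\tr E)I$. By $Q_\varrho(x_0,T)=B_\varrho(x_0)\times(T-\varrho^2,T)$ we denote a backward cylinder and by $(g)_Q$ the mean of $g$ over $Q$. Constants $C$ may change from line to line.

A viscosity $\nu\in C^\infty([0,\infty))$ is \emph{admissible} if it is constant near $0$ and near $\infty$, and
\[
\nu(s)>0,\qquad (s\nu(s))'>0\qquad\text{for all } s\ge0 .
\]
Then the stress in \eqref{fluid}, and the stress in \eqref{hencky} with $K>0$, are gradients of smooth uniformly convex potentials. More generally, we consider $C^1$ maps $A$ of the space of symmetric tensors into itself such that
\begin{equation}\label{struct}
A(0)=0,\qquad |A'(E)|\le\Lambda,\qquad A'(E)\xi\cdot\xi\ge\lambda|\xi|^2\qquad(\lambda>0)
\end{equation}
for all symmetric $E,\xi$, and three systems on $\R^d$, $d\ge2$:
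\begin{itemize}
\item[(a)] $u_{,t}-\divv A(\D u)=0$;
\item[(b)] $u_{,t}-\divv A(\D u)+\nabla\pi=0$, \ $\divv u=0$;
\item[(c)] $u_{,t}+(u\cdot\nabla)u-\divv A(\D u)+\nabla\pi=0$, \ $\divv u=0$, \ where $d\le4$.
\end{itemize}
Let $\cV=C_0^\infty(\R^d;\R^d)$ in case (a), and let $\cV$ be its solenoidal subspace in cases (b), (c). By monotonicity, (a) and (b) have a unique global solution in $C(L^2)\cap L^2_{loc}(W^{1,2})$ for each datum in $\cV$, and the flow is an $L^2$-contraction. In case (c), \emph{the solution} means the unique local solution in $L^\infty(W^{2,2})$, see Lemma \ref{lem:NS}.

\begin{mydef}\label{def:dense}
A system \emph{develops singularities from dense data} if the following holds for every $u_0\in\cV$ and $x_0\in\R^d$. For each sufficiently small $T>0$ there is $\varphi\in\cV$ with
\begin{equation}\label{pert}
\operatorname{supp}\varphi\subset B_{C\sqrt T}(x_0),\qquad |\nabla^k\varphi|\le C(k)\,T^{(1-k)/2}\quad(k\ge0),
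\end{equation}
the constants being independent of $T$, such that the solution $u$ with datum $u_0+\varphi$ exists beyond time $T$ and
\begin{equation}\label{sing}
\liminf_{\varrho\to0}\ \big(|\D u-(\D u)_{Q_\varrho}|^2\big)_{Q_\varrho}>0,\qquad Q_\varrho=Q_\varrho(x_0,T).
\end{equation}
\end{mydef}

By \eqref{sing}, $\D u$ has no representative that is continuous at $(x_0,T)$. By \eqref{pert}, $\varphi\to0$ as $T\to0$ in $W^{1,p}$ for all $p<\infty$, and in $W^{2,p}$ for all $p<d$. Our main result is the following.

\begin{theo}\label{theo:main}
\emph{(i)} There is an admissible viscosity for which \eqref{fluid} develops singularities from dense data, both for $\vartheta=1$, $d=4$ and for $\vartheta=0$, $d\ge4$.

\emph{(ii)} Let $d=4$. For every sufficiently large $K$ there is an admissible viscosity for which \eqref{hencky} develops singularities from dense data. Moreover, for the solutions in question $(\divv u)_{Q_\varrho}/\log\varrho$ has a nonzero limit as $\varrho\to0$, so their gradients are unbounded.
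\end{theo}

To state the general principle, put $w(x)=(1+|x|^2)^{-(d+3)/2}$ and $L^2_w=L^2(\R^d,w\,dx)$.

\begin{mydef}\label{def:profile}
A \emph{profile} for (a) is a stationary weak solution of (a) on $\R^d$ of the form
\[
U(x)=U_0(x)+\kappa\,x\log|x|,
\]
where $U_0$ is Lipschitz and positively homogeneous of degree one. We allow $\kappa\ne0$ only if $A(E+\tau I)=A(E)+\tau A(I)$ for all $E$ and $\tau\in\R$. A profile for (b) or (c) is a stationary weak solution of (b) of this form, with $\kappa=0$ and with pressure in $L^2_w$.
\end{mydef}

\begin{theo}\label{theo:gen}
Assume \eqref{struct} and let $U$ be a profile for one of the systems \emph{(a)}, \emph{(b)}, \emph{(c)}. There is $\gamma>0$ with the following property. For every $u_0\in\cV$, $x_0\in\R^d$ and every sufficiently small $T=r^2$ there is $\varphi\in\cV$ satisfying \eqref{pert}, such that the solution with datum $u_0+\varphi$ exists beyond time $T$ and
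\begin{equation}\label{conv}
\Big(\Big|\nabla u-(\nabla U)\Big(\frac{x-x_0}{r}\Big)\Big|^2\Big)_{Q_\varrho(x_0,T)}\le C\Big(\frac\varrho r\Big)^{2\gamma}\qquad\text{for all }0<\varrho\le r .
\end{equation}
\end{theo}

\begin{rem}
Theorem \ref{theo:gen} needs no information on the spectrum of the operator linearized at $U$. We do not claim that $T$ is the first singular time, nor that the singular data form an open set.
\end{rem}

\section{Outline of the paper}

Section \ref{sec:aux} collects facts on linear systems in $L^2_w$ and the local theory for (c). The proof of Theorem \ref{theo:main} then has two independent parts.
\begin{enumerate}
\item In Section \ref{sec:stat} we construct axially symmetric profiles in $\R^4$. As in \cite{Nec,SY,MS}, we choose the field first and read off the constitutive law afterwards. This is possible when the moduli of the strain and of the stress both decrease strictly from one pole of the sphere to the other. We achieve this to first order in Lemma \ref{lem:lin}, exactly in Lemma \ref{lem:nonlin}, and with a smooth law and a finite $K$ in Lemma \ref{lem:profile}.
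\item In Section \ref{sec:dyn} we prove Theorem \ref{theo:gen}. We run the excess decay argument of partial regularity theory \cite{DMS,Bur} with the singular map $U$ in place of an affine one. The excess then decays except in finitely many directions (Lemmas \ref{lem:step} and \ref{lem:split}), and we remove those by a degree argument. The combination of rescaling and finite-dimensional topological shooting is borrowed from the theory of blow-up for semilinear heat equations, see \cite{BrK,MZ}.
\end{enumerate}
The auxiliary results are proved in Section \ref{sec:app}, the Appendix.

\section{Useful auxiliary results}\label{sec:aux}

Let $\|\cdot\|$ be the norm of $L^2_w$ and put $[g]=g-\int gw/\int w$. The weight is chosen so that fields of linear growth belong to $L^2_w$, while quadratic polynomials do not. Let $H$ be the real Hilbert space of vector fields $g\in L^2_w$ with $g=[g]$; in cases (b), (c) we also require $\divv g=0$. For $\theta\in(0,1)$ define $T_\theta g=[\theta^{-1}g(\theta\,\cdot)]$.

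\begin{lem}\label{lem:H}
The set $\{[\phi]:\phi\in\cV\}$ is dense in $H$. Moreover, with $C_0=2^{(d+3)/4}$,
\begin{equation}\label{dil}
\|T_\theta g\|\le\theta^{-1-d/2}\|g\|_{L^2(B_1)}+C_0\,\theta^{1/2}\|g\| .
\end{equation}
\end{lem}

Let $\A(x,t)$ be measurable linear maps of symmetric tensors, with $|\A|\le\Lambda$ and $\A\xi\cdot\xi\ge\lambda|\xi|^2$. We consider
\begin{equation}\label{lin}
v_{,t}=\divv(\A\,\D v+\F)-\nabla q\qquad\text{in }\R^d\times(0,1).
\end{equation}
Denote by $\|\cdot\|_2$ the norm of $L^2(0,1;L^2_w)$. A \emph{solution} of \eqref{lin} is a distributional solution $v\in C([0,1];H)$ with $\|\nabla v\|_2+\|q\|_2<\infty$; in case (a) we require $q$ to be affine in $x$. Put $\|v\|_*=\sup_t\|v(t)\|+\|\nabla v\|_2$.

Suppose that $v$ has all these properties except $v=[v]$. Then $[v]$ is a solution. Indeed, testing with $w$ shows that $m=v-[v]$ belongs to $W^{1,2}(0,1)$, and we may add $m'(t)\cdot x$ to $q$.

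\begin{lem}\label{lem:linth}
\emph{(i)} For $g\in H$ and $\|\F\|_2<\infty$ there is a unique solution of \eqref{lin} with $v(0)=g$. It satisfies
\begin{equation}\label{energy}
\|v\|_*\le C_{lin}\big(\|g\|+\|\F\|_2\big),\qquad C_{lin}=C_{lin}(d,\lambda,\Lambda).
\end{equation}
\emph{(ii)} Let $v_k$ correspond to $(\A_k,\F_k,g_k)$ and $v$ to $(\A,0,g)$. If $\A_k\to\A$ a.e., $\|\F_k\|_2\to0$ and $g_k\rightharpoonup g$ in $H$, then $v_k(t)\to v(t)$ in $L^2(B_1)$ for every $t\in(0,1]$.
\end{lem}

\begin{lem}\label{lem:NS}
Let $d\le4$ and let $\mathcal B\subset\cV$ be bounded in $W^{2,2}$. There is $T_0>0$ such that each datum in $\mathcal B$ generates a unique solution of \emph{(c)} in $L^\infty(0,T_0;W^{2,2})$. These solutions are uniformly bounded in that space, and they depend continuously, in $C([0,T_0];L^2)$, on the datum in $L^2$.
\end{lem}

\section{Stationary profiles}\label{sec:stat}

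In this section $d=4$, $r=|x|$ and $z=x_4/r\in[-1,1]$. We identify functions of $z$ with axially symmetric functions on $S^3$ and write $\langle\cdot\rangle$ for the mean over $S^3$. Put
\[
\cD G=(1-z^2)G_z-3zG=\divv_{S^3}(G\,\nabla_{S^3}z).
\]
We look for profiles of the form
\begin{equation}\label{ansatz}
U=\kappa\,x\log r+f(z)\,x+G(z)\,(re_4-zx).
\end{equation}

\begin{lem}[Reduction]\label{lem:red}
Let $F=\frac14(3\kappa-\cD G)$ and $Z=(1-z^2)G_z$. Assume that $a,f,f_z,G,Z\in C^1[-1,1]$. Then
\begin{equation}\label{kin}
\divv U=4\kappa\log r+4(\kappa+f-F),\qquad s^2:=|\D^\circ U|^2=\tfrac43F^2+\tfrac23Z^2+\tfrac12(1-z^2)f_z^2 .
\end{equation}
If, for a constant $c$ and a function $\Pi(z)$,
\begin{align}
\tfrac12\cD(af_z)+4aF&=c,\label{rad}\\
\big(a(\tfrac23Z-\tfrac13F)\big)_z-2zaG_z+2af_z&=\Pi_z,\label{tan}
\end{align}
then $\divv(a\,\D^\circ U)=\nabla(c\log r+\Pi)$ in the sense of distributions on $\R^4$.
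\end{lem}

\begin{proof}
Use an orthonormal frame consisting of $e_r$, of $n=\nabla_{S^3}z/\sqrt{1-z^2}$ and of two further vectors. The Hessian of $z$ on $S^3$ is $-z$ times the metric. Hence $\D U-(\kappa\log r+f)I$ has the diagonal $(\kappa,\,Z-zG,\,-zG,\,-zG)$, and its only off-diagonal entry is $(\D U)_{rn}=\frac12\sqrt{1-z^2}f_z$. So the diagonal of $\D^\circ U$ is
\[
\big(F,\ \tfrac23Z-\tfrac13F,\ -\tfrac13(Z+F),\ -\tfrac13(Z+F)\big),
\]
and \eqref{kin} follows. The tensor $\sigma=a\,\D^\circ U$ is trace-free and homogeneous of degree zero. With $\tau$ marking the components tangent to the sphere,
\[
r\divv\sigma=(4\sigma_{rr}+\divv_{S^3}\sigma_{r\tau})\,e_r+4\sigma_{r\tau}+\divv_{S^3}\sigma_{\tau\tau}.
\]
Here $\sigma_{r\tau}=\frac12af_z\nabla_{S^3}z$ and $\divv_{S^3}\sigma_{\tau\tau}=(\partial_z\sigma_{nn}-2zaG_z)\nabla_{S^3}z$. This gives the equation off the $x_4$-axis. The axis is removable, since it has codimension three and the total stress is $O(1+|\log r|)$.
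\end{proof}

We first treat solenoidal fields, for which $\kappa=0$ and $F=f$. Then \eqref{tan} only defines $\Pi$, and we have to solve \eqref{rad} with $s$ and $as$ strictly decreasing. It is convenient to write $x=(x',x_4)$ and to use the variable $\zeta=x_4/|x'|=z/\sqrt{1-z^2}$. A prime on a function of $\zeta$ denotes $d/d\zeta$. Given functions $b,j,\mu$ of $\zeta$ with
\begin{equation}\label{comp}
\mu'=\zeta b'-2b,\qquad j'=-\zeta\mu',
\end{equation}
put
\begin{equation}\label{cyl}
U=\big(B(\zeta)\,x',\ |x'|\,h(\zeta)\big),\qquad B=\tfrac13(\zeta b-\mu),\qquad h=j+\zeta\mu .
\end{equation}
Then $B'=b$ and $h'=\mu$. In the cylindrical frame, $\D U$ has the diagonal $(B-\zeta b,B,B,\mu)$ and the off-diagonal entry $\frac12(b+j)$. Hence $\divv U=0$ and
\begin{equation}\label{s2}
s^2=\tfrac43\mu^2+\tfrac23\zeta^2b^2+\tfrac12(b+j)^2 .
\end{equation}
We have $f=(B+\zeta h)/(1+\zeta^2)$ and $\cD(af_z)=(1+\zeta^2)^2(af')'$. Therefore \eqref{rad} reads
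\begin{equation}\label{ode}
Pa'+Qa=2c,
\end{equation}
where
\begin{align*}
P&=(1+\zeta^2)^2f'=\tfrac83\zeta\mu+(1+\tfrac13\zeta^2)\,b+(1-\zeta^2)\,j,\\
Q&=(1+\zeta^2)^2f''+8f=b'+2\zeta j+\zeta(2+\zeta^2)\mu' .
\end{align*}
Differentiating \eqref{s2} and using \eqref{comp} we also get
\begin{equation}\label{ds}
\zeta\,(s^2)'=\mu'P+2b\,\big(j+(1+2\zeta^2)b\big).
\end{equation}

The choice $(b,j,\mu,a,c)=(0,0,1,1,0)$ is a linear flow. To perturb it, we associate with a function $\bb(\zeta)$ the functions $M,J,N$ given by
\begin{equation}\label{MJN}
M=2\bb-\zeta\bb',\qquad J=\int_{-\infty}^\zeta yM(y)\,dy,\qquad \zeta N=\bb'-1+2\zeta J+\zeta(\tfrac23-\zeta^2)M .
\end{equation}
For smooth $\bb$ with $\bb'(0)=1$, the function $N$ is smooth. Take $b=\eps\bb$, $j=\eps J$, $\mu'=-\eps M$, $a=1+\eps\alpha$ and $2c=\eps$. Then \eqref{comp} holds, and \eqref{ode} holds to first order in $\eps$ exactly when $\alpha'=M-\frac38N$. To the same order, $s'/s=-\eps M$ and $(as)'/(as)=-\frac38\eps N$. So we need $M$ and $N$ to be positive.

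An explicit example, with $\alpha=0$, is the following. With $\chi_*=\frac\pi2+\arctan\zeta$, let
\[
\bb_*=\tfrac14\big((1+3\zeta^2)\chi_*+3\zeta\big).
\]
One computes
\[
M_*=\tfrac12\Big(\chi_*+\frac{\zeta}{1+\zeta^2}\Big)=\int_{-\infty}^\zeta\frac{dy}{(1+y^2)^2},\qquad J_*=\tfrac14\big((\zeta^2-1)\chi_*+\zeta\big),\qquad N_*=\tfrac83M_* .
\]
This perturbation is regular at $\zeta=-\infty$ but grows quadratically at $+\infty$. The next lemma removes the growth.

\begin{lem}[First order]\label{lem:lin}
There are $\zeta_1>0$ and $\bb\in C^\infty(\R)$ such that $\bb=\bb_*$ near $-\infty$, $\bb'(0)=1$, $\bb=0$ on $[\zeta_1,\infty)$, and
\[
M>0\ \text{ on }(-\infty,\zeta_1),\qquad N>0\ \text{ on }(-\infty,\zeta_1],\qquad 0\le\bb\le CM\ \text{ on }[\zeta_1/2,\zeta_1].
\]
\end{lem}

\begin{proof}
Put $\Gamma=1-\frac23\zeta^2+\zeta^4>0$ and $\beta=\bb/\zeta^2$. From \eqref{MJN} we obtain
\begin{equation}\label{ident}
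\zeta^2N'=1-\Gamma M',\qquad \beta'=-\frac M{\zeta^3},\qquad N=2(\beta+J)-\frac1\zeta-\frac{\Gamma M}{\zeta^2}.
\end{equation}

\emph{Step 1: a Lipschitz function that changes sign.} Let $\bb_0=0$ for $\zeta\le-\frac12$; there $M_0=0$ and $N_0=-1/\zeta>0$. For $\zeta>-\frac12$ we continue $\bb_0$ by the condition $N_0=0$. This is the regular linear system
\[
\Gamma\bb_0'=1-2\zeta J_0-2\zeta(\tfrac23-\zeta^2)\bb_0,\qquad J_0'=\zeta(2\bb_0-\zeta\bb_0'),\qquad \bb_0(-\tfrac12)=J_0(-\tfrac12)=0 .
\]
It gives $\bb_0'(0)=1$ and $M_0(-\frac12+)=1/(2\Gamma(\frac12))$. By \eqref{ident}, $M_0'=1/\Gamma$, so $M_0>0$ for $\zeta>-\frac12$. There we have $\bb_0'=1-\zeta W$, where
\[
W=2J_0+(\tfrac23-\zeta^2)M_0,\qquad W'=(\tfrac23-\zeta^2)/\Gamma .
\]
Now $\Gamma\le1$ on $[-\frac12,0]$, and $\int_0^\infty\Gamma^{-1}d\zeta=\int_0^\infty\zeta^2\Gamma^{-1}d\zeta=\pi\sqrt3/4$. Hence
\begin{equation}\label{key}
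W(+\infty)=\frac{5}{24\,\Gamma(\frac12)}+\int_{-1/2}^\infty\frac{\frac23-\zeta^2}{\Gamma}\,d\zeta\ \ge\ \frac5{24}+\frac7{24}-\frac{\pi\sqrt3}{12}=\frac{6-\pi\sqrt3}{12}>0 .
\end{equation}
Thus $\bb_0(\zeta_2)<0$ for some $\zeta_2>0$. Fix $\delta\in(0,1)$ so small that $\bb=(1-\delta)\bb_0+\delta\bb_*$ is negative at $\zeta_2$. Since $N$ depends affinely on $\bb$, this function has $M\ge\delta M_*$ and $N\ge\delta N_*$.

\emph{Step 2: corrections for $\zeta<0$.} We now modify $M$ and recover $\bb$ from $\beta=-\int_{-\infty}^\zeta My^{-3}dy$. A change of $M$ within $(-\infty,-\frac14]$ adds constants to $\beta$ and $J$ to the right of $-\frac14$. So it adds a multiple of $\zeta^2$ to $\bb$ there, and it preserves $\bb'(0)=1$.

First, we remove the jump of $M_0$ by multiplying it by a smooth cutoff with values in $[0,1]$, which vanishes near $-\frac12$ and equals $1$ outside a short interval. Second, we raise $M=\delta M_*$ smoothly on $(-\infty,-R]$ so that $M\le M_*$, with equality near $-\infty$.

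On $(-\infty,-1]$ we have $M\le M_*$ and $(\beta+J)'=(\zeta-\zeta^{-3})M$, where $\zeta-\zeta^{-3}\le0$. So \eqref{ident} gives $N\ge N_*$ there. On $[-1,\zeta_2]$ the function $M$ has not increased, and the changes of $\beta$ and $J$ are as small as we wish if the interval is short and $R$ is large. So $N>0$ there by \eqref{ident}, and still $\bb(\zeta_2)<0$. Now $\bb$ is smooth and $M>0$ everywhere.

\emph{Step 3: cutting off.} On $(0,\infty)$ the function $\beta$ decreases strictly from $+\infty$, since $\bb(0)=M(0)/2>0$. Let $\zeta_*<\zeta_2$ be its zero. Take a smooth nonincreasing $\chi$ that equals $1$ on $(-\infty,-1]$ and is positive exactly on $(-\infty,0)$. Replace $M$ by $\chi((\zeta-\zeta_1)/\ell)M$, where $\ell>0$ is small and $\zeta_1\in[\zeta_*,\zeta_*+\ell]$, keeping $\bb$ unchanged for $\zeta\le\zeta_1-\ell$.

The new value $\beta(\zeta_1)$ is positive for $\zeta_1=\zeta_*$ and negative for $\zeta_1=\zeta_*+\ell$. We choose $\zeta_1$ so that it vanishes. Then $\bb=0$ on $[\zeta_1,\infty)$. Again $M$ has not increased, and $\beta+J$ has changed by $O(\ell)$ on $(-\infty,\zeta_1]$, so $N>0$ there. Finally, since $\chi$ is monotone, $0\le\beta(\zeta)=\int_\zeta^{\zeta_1}My^{-3}dy\le CM(\zeta)$ on $[\zeta_1/2,\zeta_1]$.
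\end{proof}

Observe that $N(\zeta_1)=2J(\zeta_1)-1/\zeta_1$, so $J(\zeta_1)>0$. The perturbation therefore leaves a conical term $\eps J(\zeta_1)|x'|e_4$ near the positive half-axis. We round it off in a thin core, where the viscosity will be small.

\begin{lem}[An exact solution]\label{lem:nonlin}
There are a solenoidal field \eqref{ansatz} with $\kappa=0$, smooth in $\R^4\setminus\{0\}$, a positive function $a\in C^1[-1,1]$ and a constant $c>0$ such that \eqref{rad} holds, $f(-1)>0>f_z(-1)$, and
\begin{equation}\label{mono}
s>0,\qquad s_z<0,\qquad (as)_z<0\qquad\text{on }[-1,1].
\end{equation}
\end{lem}

\begin{proof}
We take $2c=\eps$. We choose first $\eps$ small and then $L\ge\eps^{-2}$ large. The $O$-terms in $\eps$ are uniform in $L$.

\emph{Step 1: the field.} Let $\alpha'=M-\frac38N$, with $\alpha=0$ near $-\infty$. We have $Q=(1+\zeta^2)^2b'-2\zeta(2+\zeta^2)b+2\zeta j$. So for $a=1+\eps\alpha$, the equations \eqref{comp}, \eqref{ode} form a regular linear system for $(b,j,\mu)$. The triple
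\begin{equation}\label{triple}
\Big(\eps\bb,\ \eps J,\ 1-\eps\int_{-\infty}^\zeta M\Big)
\end{equation}
solves it exactly near $-\infty$, and up to $O(\eps^2)$ on compact sets. Let $(\hat b,\hat j,\hat\mu)$ be the exact solution that equals \eqref{triple} near $-\infty$. It differs from \eqref{triple} by $O(\eps^2)$ in $C^1(-\infty,\zeta_1]$.

Fix a smooth concave function $p(y)$ with $p_y>0$, such that $p=y$ on $[0,1]$ and $p=2-y^{-2}$ for $y\ge2$. Put
\[
\psi=p/y,\qquad \omega(y)=\int_y^\infty|\psi_y(\xi)|\,\xi^{-4}d\xi,\qquad b_L=-j_1L^{-4}\zeta^2\,\omega(\zeta/L),
\]
with a constant $j_1$. Since $0\le-\psi_y\le\psi/y$, we have $0<\omega\le\psi/(4y^4)$. Let $\chi$ be a smooth cutoff equal to $1$ for $\zeta\le\zeta_1/4$ and to $0$ for $\zeta\ge\zeta_1/2$. Define
\[
b=\chi\hat b+(1-\chi)(\eps\bb+b_L),
\]
and continue $j=\hat j$, $\mu=\hat\mu$ from $(-\infty,\zeta_1/4]$ by \eqref{comp}. The value $j(\zeta_1)$ is an affine function of $j_1$ with slope $O(L^{-4})$. So we can choose $j_1$ such that $j(\zeta_1)=j_1$, and then $j_1=\eps J(\zeta_1)+O(\eps^2)>0$. The triple $(b,j,\mu)$ still differs from \eqref{triple} by $O(\eps^2)$ in $C^1(-\infty,\zeta_1]$. For $\zeta\ge\zeta_1$ and $y=\zeta/L$,
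\begin{equation}\label{core}
b=b_L<0,\qquad \mu'=\frac{j_1|\psi_y|}{L\zeta}\ge0,\qquad j=j_1\psi,\qquad (1+2\zeta^2)|b|\le\tfrac34\,j .
\end{equation}
The last inequality follows from the bound on $\omega$ if $\zeta\ge1$, and from the largeness of $L$ otherwise. In particular $\mu=1+O(\eps)$ on $\R$, so $s$ is bounded away from zero.

Near $\zeta=\pm\infty$ the functions $b,j$ are odd, and $\mu$ is even, analytic functions of $1/\zeta$. Hence $B$ and $h/\zeta$ are analytic in $\zeta^{-2}=|x'|^2/x_4^2$, and the field \eqref{cyl} is smooth in $\R^4\setminus\{0\}$. Also $f(-1)=\mu(-\infty)=1$, and \eqref{rad} at $z=-1$, where $a=1$, gives $\frac32f_z(-1)=c-4<0$.

\emph{Step 2: the sign of $P$.} On $[\zeta_1/4,\zeta_1]$ we have $P=\frac83\zeta+O(\eps)$. On $[\zeta_1,L]$ the functions $j=j_1$ and $\mu$ are constant and $b=-b_1\zeta^2$, with $b_1=j_1L^{-4}\omega(0)$. Thus $P$ is concave there and $Q=2(j_1-b_1)\zeta$. On $[L,\infty)$ we have $\zeta j\ge j_1L$, which is large, so $P\le3\zeta-\frac12\zeta^2j<0$. Consequently $P$ has exactly one zero $\zeta_0$ in $[\zeta_1/4,\infty)$. It lies in $(\zeta_1,L)$, and as $\eps\to0$
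\begin{equation}\label{node}
j_1\zeta_0\to\tfrac83,\qquad P'(\zeta_0)\to-\tfrac83,\qquad Q(\zeta_0)\to\tfrac{16}3 .
\end{equation}

\emph{Step 3: $s$ decreases.} On $(-\infty,\zeta_1/2]$, formula \eqref{s2} gives $s'/s=-\eps M\,(1+O(\eps))$. Here we use that near $-\infty$ we have $M\sim\frac13|\zeta|^{-3}$, while the quadratic terms are $O(\eps^2|\zeta|^{-3})$.

On $[\zeta_1/2,\zeta_1]$ we have $\mu'=-\eps M$ and $b=\eps\bb+b_L$ with $0\le\bb\le CM$. So \eqref{ds} gives
\[
\zeta(s^2)'=-\eps M\,\big(P+O(\eps)\big)+2b_L\big(j+(1+2\zeta^2)b_L\big).
\]
The last term is negative in a fixed neighborhood of $\zeta_1$, because $J(\zeta_1)>0$. Outside this neighborhood it is $O(\eps^2)$ and $M$ is bounded below. So $s'<0$.

On $[\zeta_1,\infty)$ the second term in \eqref{ds} is negative by \eqref{core}. The first vanishes for $\zeta\le L$ and is nonpositive for $\zeta\ge L$. For large $\zeta$ it is of the exact order $\zeta^{-2}$. Altogether $s'\le-c_1(1+\zeta^2)^{-3/2}$ on $\R$ for some $c_1>0$, that is, $s_z\le-c_1$.

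\emph{Step 4: the coefficient.} Let $a=1+\eps\alpha$ on $(-\infty,\zeta_1/4]$, and continue $a$ by \eqref{ode} up to $\zeta_0$. Then $a=1+\eps\alpha+O(\eps^2)$ in $C^1(-\infty,\zeta_1]$. Near $-\infty$ we have $as=s$. On the remaining compact part of $(-\infty,\zeta_1]$,
\[
(as)'/(as)=-\tfrac38\eps N+O(\eps^2)<0 .
\]
Since $M(\zeta_1)=0$, also $a'(\zeta_1)<0$.

On $[L,\infty)$ we use the variable $\sigma=y^{-2}\in[0,1]$ and put $\tilde a=j_1La/\eps$. By \eqref{core}, equation \eqref{ode} becomes
\[
2\sigma p_L\,\tilde a_\sigma+q_L\,\tilde a=1,\qquad p_L=-\frac{P}{j_1L\zeta},\qquad q_L=\frac{Q}{j_1L}.
\]
The coefficients are smooth in $\sigma\in[0,1]$. As $L\to\infty$ they converge in $C^1[0,1]$ to $p$ and to $2p+y^2|\psi_y|=3p+2\sigma p_\sigma$, respectively. We take the bounded solution
\[
\tilde a(\sigma)=\int_0^1\frac1{2p_L(\tau\sigma)}\exp\Big(-\int_\tau^1\frac{q_L}{2p_L}(\xi\sigma)\,\frac{d\xi}{\xi}\Big)\frac{d\tau}\tau .
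\]
Since $q_L/(2p_L)\ge\frac12$ for large $L$, it converges in $C^1[0,1]$ to the bounded solution $1/(3p)$ of the limit equation. As $p_\sigma<0$, we get $a>0$ and $a_\sigma>0$ on $[0,1]$ for large $L$. In particular $a$ is $C^1$ up to $z=1$, and $a'<0$ on $[L,\infty)$. We continue this solution by \eqref{ode} down to $\zeta_0$.

The two pieces fit together. By \eqref{node}, $Q$ and $P'+Q$ are positive at $\zeta_0$. So the affine function $\bar a$ with
\[
\bar a(\zeta_0)=\frac{\eps}{Q(\zeta_0)},\qquad \bar a'=-\frac{Q'\bar a}{P'+Q}(\zeta_0)<0
\]
solves \eqref{ode} up to $O(|\zeta-\zeta_0|^2)$. The solutions of the homogeneous equation are of the order $|\zeta-\zeta_0|^m$, where $m=-Q(\zeta_0)/P'(\zeta_0)>\frac32$. Variation of constants gives $a-\bar a=O(|\zeta-\zeta_0|^{3/2})$ on either side, and then the equation gives $a'-\bar a'=O(|\zeta-\zeta_0|^{1/2})$. Thus $a$ is $C^1$ across $\zeta_0$.

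It remains to see that $a'<0$ on $[\zeta_1,L]$. At a zero of $a'$ we would have $Qa=\eps$, hence $a>0$, and $Pa''=-Q'a<0$. This excludes a first zero in $(\zeta_1,\zeta_0)$, where $P>0$ and $a''\ge0$. It also excludes a last zero in $(\zeta_0,L)$, where $P<0$ and $a''\le0$. So on $[\zeta_1,\infty)$ the function $a$ decreases to a positive limit. Together with Step 3 this gives \eqref{mono}.
\end{proof}

\begin{lem}[Profiles]\label{lem:profile}
Let $d=4$. There is an admissible viscosity for which \eqref{fluid} has a profile with nonconstant $|\D U|$. For each sufficiently large $K$ there is an admissible viscosity for which \eqref{hencky} has a profile with $\kappa\ne0$.
\end{lem}

\begin{proof}
Put $\eta=1/K$, where $\eta=0$ stands for the incompressible case. For $g\in C^k[-1,1]$ let
\[
\cI g(z)=(1-z^2)^{-3/2}\int_{-1}^z\big(g(y)-\langle g\rangle\big)\sqrt{1-y^2}\,dy
\]
be the unique bounded solution of $\cD(\cI g)=g-\langle g\rangle$. The substitution $1+y=\tau(1+z)$, and its analogue at $z=1$, show that $\cI$ is bounded on $C^k[-1,1]$.

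Given $F,a\in C^1[-1,1]$ with $a>0$, we put
\[
\kappa=\tfrac43\langle F\rangle,\qquad G=-4\,\cI F,\qquad c=4\langle aF\rangle,\qquad Y=-8a^{-1}\cI(aF).
\]
Then $F=\frac14(3\kappa-\cD G)$, the function $Z=3zG-4(F-\langle F\rangle)$ is $C^1$, and \eqref{rad} holds with $Y$ in place of $f_z$. Define $\Pi_z\in C^0$ by \eqref{tan}, again with $Y$ in place of $f_z$. The map
\[
\Phi(F,a,\eta)=\big(a\,(F_z-Y-\tfrac\eta4\Pi_z),\ 4\kappa+\eta c\big)\in C^0[-1,1]\times\R
\]
is smooth. At a zero of $\Phi$ we set $f=F-\kappa-\frac\eta4\Pi$. Then $f_z=Y$, and by Lemma \ref{lem:red} the field \eqref{ansatz} solves
\begin{equation}\label{lame}
\divv(a\,\D^\circ U)=\nabla\pi,\qquad \divv U=-\eta\pi,\qquad \pi=c\log r+\Pi .
\end{equation}
Lemma \ref{lem:nonlin} provides a zero $(F_0,a_0,0)$. By \eqref{kin}, $s\in C^1$ depends continuously on $(F,a)$. So \eqref{mono} and $c>0$ hold at all nearby zeros.

We claim that the derivative of $\Phi$ in $(F,a)$ at $(F_0,a_0,0)$ is onto, even if the variation $\alpha$ of $a$ is restricted to a suitable finite-dimensional space $X$ of smooth functions. This derivative is
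\[
(\phi,\alpha)\mapsto\Big(a_0\phi_z+\alpha F_{0,z}+8\,\cI(a_0\phi+\alpha F_0),\ \tfrac{16}3\langle\phi\rangle\Big).
\]
In $\phi$ it is a compact perturbation of an isomorphism, so its range is closed, and it suffices to reach smooth right-hand sides. The second component prescribes $\langle\phi\rangle$. Applying $\cD$ to the first one, we obtain for $\phi_0=\phi-\langle\phi\rangle$ an equation
\[
\mathcal A\phi_0:=\cD(a_0\phi_{0,z})+8\big(a_0\phi_0-\langle a_0\phi_0\rangle\big)=g-\cD(\alpha F_{0,z})-8\big(\alpha F_0-\langle\alpha F_0\rangle\big),
\]
with a given continuous $g$ of mean zero. Here $\mathcal A$ is a self-adjoint elliptic operator on axially symmetric functions of mean zero on $S^3$. Weak solutions are continuous on $S^3$. Integrating the equation back, we see that they belong to $C^1[-1,1]$ and solve the original problem.

By the Fredholm alternative, the claim follows if no nonzero $\psi\in\ker\mathcal A$ is orthogonal to the terms with $\alpha$ for all smooth $\alpha$. Such a $\psi$ would satisfy
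\[
(1-z^2)F_{0,z}\,\psi_z=8F_0\,\psi .
\]
Since $F_0(-1)>0>F_{0,z}(-1)$, a bounded solution of this equation vanishes near $z=-1$. Then $\mathcal A\psi=0$ gives $\langle a_0\psi\rangle=0$, and $\psi=0$ by uniqueness for linear ordinary differential equations. This proves the claim.

By the implicit function theorem, for each $a_1$ close to $a_0$ in $C^1$ and each small $\eta\ge0$ there is a zero $(F,a_1+\alpha,\eta)$ of $\Phi$ close to $(F_0,a_0,0)$, with $\alpha\in X$. We take for $a_1$ a polynomial. Then \eqref{lame} is a linear Stokes or Lam\'e system with coefficients that are smooth away from the origin. Hence $U$ is smooth there, and $s\in C^\infty[-1,1]$.

By \eqref{mono}, the formula $\nu(s(z))=a(z)$ defines a smooth positive function on $[s(1),s(-1)]\subset(0,\infty)$ with $(s\nu)'>0$. We extend $s\nu(s)$ to a smooth function on $[0,\infty)$ with positive derivative, proportional to $s$ near $0$ and near $\infty$. This viscosity is admissible, and \eqref{lame} says that $U$ is a profile. For $\eta>0$ we have $\kappa=-\eta c/4\ne0$, and the stress in \eqref{hencky} has the property required in Definition \ref{def:profile}.
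\end{proof}

\section{Formation of singularities}\label{sec:dyn}

Let $A$ and $U$ be as in Theorem \ref{theo:gen}. Put $U_\varrho=\varrho^{-1}U(\varrho\,\cdot)=U+(\kappa\log\varrho)\,x$ and
\[
\A[v]=\int_0^1A'(\D U+\tau\D v)\,d\tau .
\]
By Definition \ref{def:profile}, the coefficient $\A[0]$ is homogeneous of degree zero, and
\begin{equation}\label{diff}
A(\D U_\varrho+\D v)-A(\D U_\varrho)=\A[v]\,\D v\qquad\text{for all }\varrho>0 .
\end{equation}
For $g\in H$ let $v$ solve \eqref{lin} with $\A=\A[0]$, $\F=0$ and $v(0)=g$. Define
\[
\cL_\theta g=T_\theta\,v(1-\theta^2).
\]
The function $t\mapsto T_\theta v(1-\theta^2+\theta^2t)$ solves the same system. Hence $\cL_{\theta'}\cL_\theta=\cL_{\theta'\theta}$.

\begin{lem}[Linearization]\label{lem:step}
Let $C_1=6C_0C_{lin}$. For every $\theta\in(0,1)$ there is $\delta\in(0,1)$ with the following property. If $0<\rho\le\delta$ and $v$ solves \eqref{lin} with $\A=\A[v]$, $\|v(0)\|\le2\rho$ and $\|\F\|_2\le\delta\rho$, then
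\[
\|T_\theta\,v(1-\theta^2)-\cL_\theta\,v(0)\|\le C_1\theta^{1/2}\rho .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $v_k,\rho_k,\F_k$ with $\delta_k\to0$. By \eqref{energy}, $\|v_k\|_*\le3C_{lin}\rho_k\to0$. Along a subsequence, $\A[v_k]\to\A[0]$ a.e.\ and $v_k(0)/\rho_k$ converges weakly in $H$. Let $\bar v_k$ solve \eqref{lin} with $\A=\A[0]$, $\F=0$ and $\bar v_k(0)=v_k(0)$.

By Lemma \ref{lem:linth}(ii), $v_k/\rho_k$ and $\bar v_k/\rho_k$ have the same limit in $L^2(B_1)$ at time $1-\theta^2$. Their difference is bounded in $H$ by $5C_{lin}$. So \eqref{dil} gives
\[
\limsup_{k\to\infty}\rho_k^{-1}\big\|T_\theta(v_k-\bar v_k)(1-\theta^2)\big\|\le5C_0C_{lin}\theta^{1/2},
\]
which is a contradiction.
\end{proof}

\begin{lem}[Splitting]\label{lem:split}
There are $\gamma\in(0,\frac12)$, $\theta\in(0,1)$ and complementary bounded projections $\sP_\pm$ in $H$, commuting with $\cL_\theta$, such that $H_+=\sP_+H$ has finite positive dimension and
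\begin{equation}\label{split}
\|\cL_\theta\sP_+g\|\ge2\theta^\gamma\|\sP_+g\|,\qquad \|\cL_\theta\sP_-g\|\le\tfrac12\theta^\gamma\|\sP_-g\|,\qquad C_1\|\sP_\pm\|\,\theta^{1/2}\le\tfrac12\theta^\gamma .
\end{equation}
\end{lem}

\begin{proof}
Let $g_k\rightharpoonup0$ and $\|g_k\|\le1$. Lemma \ref{lem:linth}(ii) and \eqref{dil} give $\limsup\|\cL_\theta g_k\|\le C_0\theta^{1/2}$. As $H$ is a Hilbert space, the distance from $\cL_\theta$ to the compact operators is at most $C_0\theta^{1/2}$. Apply this to $\cL_{2^{-m}}=\cL_{1/2}^m$ and let $m\to\infty$. It follows that the essential spectral radius of $\cL_{1/2}$ is at most $2^{-1/2}$.

Outside the closed disc of this radius, the spectrum of the complexification of $\cL_{1/2}$ consists of isolated eigenvalues of finite algebraic multiplicity. Choose $\gamma\in(0,\frac12)$ such that the circle of radius $2^{-\gamma}$ misses the spectrum. Let $\sP_+$ and $\sP_-$ be the spectral projections for its exterior and its interior. They are real, and $H_+$ is finite-dimensional. It is nontrivial, because $\cL_{1/2}$ fixes the infinitesimal rotations. By the spectral radius formula, \eqref{split} holds for $\theta=2^{-m}$ with $m$ large.
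\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gen}]
Let $x_0=0$. Take $\gamma,\theta,\sP_\pm$ from Lemma \ref{lem:split} and $\delta$ from Lemma \ref{lem:step}. Put $\rho_k=\delta\theta^{\gamma k}$ and $\Omega_{-1}=\{\xi\in H_+:\|\xi\|<2\delta\}$.

\emph{Step 1: a finite-dimensional family of smooth data.} By Lemma \ref{lem:H}, we can approximate $[U-\nabla u_0(0)x]$ and the elements of a basis of $H_+$ by fields $[\phi]$ with $\phi\in\cV$. This gives an affine map $\xi\mapsto\phi_\xi$ from $H_+$ to $\cV$ such that
\[
\big\|\sP_\pm\big([\nabla u_0(0)x+\phi_\xi-U]-\xi\big)\big\|\le\delta/4\qquad\text{for }\xi\in\overline\Omega_{-1}.
\]
For these $\xi$, the fields $\varphi=r\phi_\xi(\cdot/r)$ satisfy \eqref{pert} with $T=r^2$. The data $u_0+\varphi$ are bounded in $W^{2,2}$, uniformly in $\xi$ and $r\le1$. So for small $r$ the solutions $u$ exist beyond time $r^2$. In case (c) they are uniformly bounded in $L^\infty(L^8)$, by Lemma \ref{lem:NS}.

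With $r_k=r\theta^k$, define for $t\in[0,1]$
\[
u_k(x,t)=r_k^{-1}\,u\big(r_kx,\ r^2-r_k^2+r_k^2t\big),\qquad v_k=[u_k-U_{\theta^k}],\qquad g_k(\xi)=v_k(0).
\]
Each $g_k:\overline\Omega_{-1}\to H$ is continuous, and $g_{k+1}=T_\theta v_k(1-\theta^2)$. By dominated convergence, $[r^{-1}u_0(r\,\cdot)]\to\nabla u_0(0)x$ in $H$ as $r\to0$. So for small $r$
\begin{equation}\label{start}
\|\sP_+g_0(\xi)-\xi\|\le\delta/2,\qquad\|\sP_-g_0(\xi)\|\le\delta/2 .
\end{equation}

\emph{Step 2: one scale.} The pressure of $u$, if present, is obtained from $A(\D u)$ and $u\otimes u$ by Riesz transforms, so it is square integrable. By \eqref{diff}, $v_k$ is therefore a solution of \eqref{lin} with $\A=\A[v_k]$. The forcing is $\F_k=0$ in cases (a), (b), and $\F_k=-r_k^2\,[u_k]\otimes u_k$ in case (c). In the latter case $d\le4$ and $[u_k]=[U]+v_k$. The inequalities of H\"older and Sobolev give
\[
\|\F_k\|_2\le r_k^2\,\|u_k\|_{L^\infty(L^8)}\,\big\|[u_k]\sqrt w\big\|_{L^2(L^{8/3})}\le C\,r_k^{1-d/8}\big(1+\|v_k\|_*\big).
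\]
Suppose that
\begin{equation}\label{ind}
\|\sP_+g_k(\xi)\|\le\rho_k,\qquad\|\sP_-g_k(\xi)\|\le\rho_k .
\end{equation}
Then \eqref{energy} gives $\|v_k\|_*\le C_{lin}(2+\|\F_k\|_2)$. If $r$ is small, independently of $k$ and $\xi$, we conclude that $\|\F_k\|_2\le Cr^{1/2}\theta^{k/2}\le\delta\rho_k$. Hence \eqref{ind} implies, by \eqref{energy}, Lemma \ref{lem:step} and \eqref{split},
\begin{equation}\label{onestep}
\|v_k\|_*\le3C_{lin}\rho_k,\qquad\|\sP_+g_{k+1}-\cL_\theta\sP_+g_k\|\le\tfrac12\rho_{k+1},\qquad\|\sP_-g_{k+1}\|\le\rho_{k+1}.
\end{equation}

\emph{Step 3: the choice of $\xi$.} Define the open sets
\[
\Omega_k=\{\xi\in\Omega_{k-1}:\ \|\sP_+g_k(\xi)\|<\rho_k\},\qquad k\ge0 .
\]
We show by induction that \eqref{ind} holds on $\overline\Omega_k$, that $\|\sP_+g_k\|=\rho_k$ on $\partial\Omega_k$, and that the Brouwer degree $\deg(\sP_+g_k,\Omega_k,0)$ is nonzero.

For $k=0$ this follows from \eqref{start} and excision: on $\partial\Omega_{-1}$ the map $\sP_+g_0$ has norm greater than $\rho_0$ and is homotopic to the identity without zeros. Assume the three statements for $k$. On $\partial\Omega_k$ we have $\|\cL_\theta\sP_+g_k\|\ge2\rho_{k+1}$. By \eqref{onestep}, the segment from $\cL_\theta\sP_+g_k$ to $\sP_+g_{k+1}$ stays there at distance at least $\frac32\rho_{k+1}$ from zero. So $\overline\Omega_{k+1}\subset\Omega_k$, and
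\[
\deg(\sP_+g_{k+1},\Omega_{k+1},0)=\deg(\sP_+g_{k+1},\Omega_k,0)=\deg(\cL_\theta\sP_+g_k,\Omega_k,0)\ne0,
\]
because $\cL_\theta$ is invertible on $H_+$. The other two statements follow from $\overline\Omega_{k+1}\subset\Omega_k$ and from \eqref{onestep}.

The sets $\overline\Omega_k$ are thus nonempty, compact and nested. For $\xi$ in their intersection, \eqref{onestep} gives $\|\nabla v_k\|_2\le C\theta^{\gamma k}$ for all $k$. Restricting this to $B_1$ and scaling back, we obtain \eqref{conv} for $\varrho=r_k$, and hence for all $\varrho\le r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
For $d=4$ take the viscosities and profiles of Lemma \ref{lem:profile}. For $d>4$, extend the incompressible profile by zero components, independently of $x_5,\dots,x_d$. Its pressure is $\frac c2\log(x_1^2+\dots+x_4^2)+O(1)$, which belongs to $L^2_w(\R^d)$, so the extension is again a profile.

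Now apply Theorem \ref{theo:gen}. The mean square oscillation of $\D U$ on $B_\varrho$ is positive and independent of $\varrho$. So \eqref{conv} implies \eqref{sing}. In case (ii), \eqref{conv} and \eqref{kin} give in addition $(\divv u)_{Q_\varrho}=4\kappa\log(\varrho/r)+O(1)$, where $\kappa\ne0$.
\end{proof}

\section{Conclusions}

From dimension four on, a smooth and uniformly monotone law depending on the shear rate alone does not propagate smoothness. Partial regularity is therefore the right form of the theory for such systems, also for the Cauchy problem with smooth data.

Two problems are left. The first is dimension three. Theorem \ref{theo:gen} is available there, with or without convection, so a single non-affine profile would produce singularities from dense data. Put differently, a proof of global smoothness for a law satisfying \eqref{struct} must contain a Liouville theorem for its profiles. Our construction of a profile rests on the inequality \eqref{key}, and we have no three-dimensional substitute for it.

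The second problem is the power law. Our viscosity increases on one range of shear rates and decreases on another, and the construction uses both. It would be interesting to know whether a monotone viscosity suffices in dimension four, and to extend Theorem \ref{theo:gen} to $p$-growth and to profiles of degree less than one.

\section{Appendix}\label{sec:app}

Here we prove the results of Section \ref{sec:aux}.

\begin{proof}[Proof of Lemma \ref{lem:H}]
Multiply $g\in H$ by a cutoff $\chi$ that equals $1$ on $B_R$ and is supported in $B_{2R}$. In the solenoidal case, correct the divergence $g\cdot\nabla\chi$, which has mean zero, by Bogovski\u\i's operator on $B_{2R}\setminus B_R$. The $L^2$ norm of the correction is at most $C\|g\|_{L^2(B_{2R}\setminus B_R)}$, with $C$ independent of $R$, and $w$ is comparable to a constant on this annulus. Letting $R\to\infty$ and mollifying gives the density.

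The map $g\mapsto[g]$ is an orthogonal projection in $L^2_w$. So a change of variables gives
\[
\|T_\theta g\|^2\le\theta\int|g|^2(\theta^2+|x|^2)^{-(d+3)/2}dx .
\]
Splitting the integral at $|x|=1$ yields \eqref{dil}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linth}]
\emph{The pressure.} Let $v$ be a solution and put $\Sigma=\A\D v+\F$. We claim that, after subtracting a function of time from $q$,
\begin{equation}\label{press}
\|q(t)\|\le C\|\Sigma(t)\|\qquad\text{for a.e.\ }t.
\end{equation}
In cases (b), (c) we have $\Delta q=\divv\divv\Sigma$. Write $\Sigma=\sum_{j\ge0}\Sigma_j$, where $\Sigma_0$ is the restriction to $B_1$ and $\Sigma_j$ the restriction to $B_{2^j}\setminus B_{2^{j-1}}$. Put $m_j=2^{-jd/2}\|\Sigma_j\|_{L^2}$, so that $\|\Sigma\|^2$ is comparable to $\sum2^{-3j}m_j^2$.

The function $q_j=\Delta^{-1}\divv\divv\Sigma_j$ satisfies $\|q_j\|_{L^2}\le\|\Sigma_j\|_{L^2}$, and for $j\ge1$ it is harmonic in $B_{2^{j-1}}$. Let $\ell_j$ be its first-order Taylor polynomial at the origin, and let $\ell_0=0$. Interior estimates for harmonic functions give, for all $k\ge0$,
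\[
2^{-3k/2}\big(|q_j-\ell_j|^2\big)_{B_{2^k}}^{1/2}\le C\,2^{-3k/2}\min\{4^{k-j},2^{k-j}\}\,m_j=C\,2^{-|k-j|/2}\,2^{-3j/2}m_j .
\]
By Young's inequality for sequences, $\bar q=\sum_j(q_j-\ell_j)$ satisfies $\|\bar q\|\le C\|\Sigma\|$. The difference $q-\bar q$ is harmonic and belongs to $L^2_w$. So it is $O(|x|^{3/2})$, and hence affine. In case (a) the same is true with $\bar q=0$.

Finally, test \eqref{lin} with $w$. Since $\int vw=0$, we get $\nabla(q-\bar q)\int w=\int(\bar qI-\Sigma)\nabla w$. As $|\nabla w|\le Cw$, this proves \eqref{press}.

\emph{Proof of} (i). The function $v\sqrt w$ belongs to $L^2(W^{1,2})$ and its time derivative to $L^2(W^{-1,2})$. So we may test with $vw$. In case (a) the term with $q$ vanishes, and in the other cases it equals $\int q\,v\cdot\nabla w$. By \eqref{press},
\[
\frac12\frac d{dt}\|v\|^2+\lambda\|\D v\|^2\le\|\F\|\,\|\nabla v\|+C\big(\|\D v\|+\|\F\|\big)\|v\| .
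\]
Korn's inequality for $v\sqrt w$ gives $\|\nabla v\|\le C(\|\D v\|+\|v\|)$. Gronwall's lemma now yields \eqref{energy} and uniqueness.

If $g=[\phi]$ with $\phi\in\cV$ and $\F$ is square integrable, take the usual finite energy solution $\tilde v$ with datum $\phi$. Its pressure is square integrable, so $v=[\tilde v]$ is a solution. The general case follows by density, from \eqref{energy} and \eqref{press}.

\emph{Proof of} (ii). The difference $y_k=v_k-v$ solves \eqref{lin} with the coefficient $\A_k$, the forcing $\F_k'=\F_k+(\A_k-\A)\D v$ and the datum $g_k-g\rightharpoonup0$. We have $\|\F_k'\|_2\to0$. The norms $\|y_k\|_*$, and the norms of the pressures, are bounded.

Every weak limit point of $y_k$ solves \eqref{lin} with the coefficient $\A$ and zero data, so it vanishes. By the Aubin--Lions lemma, $y_k\to0$ in $L^2(B_2\times(0,1))$. Let $\chi\in C_0^\infty(B_2)$ equal $1$ on $B_1$. Testing with $t\chi^2y_k$ and dropping the dissipation, we get
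\[
t\,\|y_k(t)\|_{L^2(B_1)}^2\le C\big(\|y_k\|_{L^2(B_2\times(0,1))}+\|\F_k'\|_2\big)\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:NS}]
We estimate the time derivative first, as in \cite{NS}. Consider the Galerkin approximations given by the $L^2$-projection onto solenoidal fields with Fourier transform supported in a large ball. They exist globally, by the energy inequality. Put
\[
X(t)=1+\sup_{[0,t]}\big(\|u\|_{W^{2,2}}+\|u_{,t}\|_{L^2}\big).
\]
Then $X(0)\le C$, where $C$ denotes constants depending only on $\mathcal B$, $d$, $\lambda$ and $\Lambda$. Differentiate the system in time and test with $u_{,t}$. This gives
\[
\frac d{dt}\|u_{,t}\|_{L^2}^2+\lambda\|\nabla u_{,t}\|_{L^2}^2\le2\|\nabla u\|_{L^4}\|u_{,t}\|_{L^4}\|u_{,t}\|_{L^2}.
\]
Since $W^{1,2}\subset L^4$, we obtain $\|u_{,t}\|_{L^2}^2\le Ce^{CtX^2}$. Testing the system with $-\Delta u$ gives
\[
\tfrac\lambda2\|\nabla^2u\|_{L^2}^2\le\|u_{,t}\|_{L^2}\|\Delta u\|_{L^2}+\|\nabla u\|_{L^3}^3 .
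\]
The function $y=u-u(0)$ satisfies $\|y\|_{L^2}\le tX$. Hence
\[
\|\nabla y\|_{L^3}^3\le\|y\|_{L^2}^{1/2}\,\|\nabla^2y\|_{L^2}^{1/2}\,\|\nabla y\|_{L^4}^2\le Ct^{1/2}X^3 ,
\]
while $\|\nabla u(0)\|_{L^3}\le C$. Altogether, $X^2\le Ce^{CtX^2}+Ct^{1/2}X^3$. By continuity, $X$ is bounded on an interval $[0,T_0]$, uniformly in the datum and in the approximation.

These bounds give local strong convergence of the gradients along a subsequence, so we can pass to the limit. The difference of two solutions in $L^\infty(W^{2,2})$ satisfies the same differential inequality as $u_{,t}$. This gives uniqueness and continuous dependence.
\end{proof}

\end{document}
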